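\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{const}[proposition]{Construction}
\newtheorem*{convention}{Conventions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}
\title{Transfinite Milnor invariants of links in the $3$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the transfinite lower central series quotients of the group of a link in $S^3$ contain information that no Milnor invariant of finite length detects. This answers, for classical links, a problem posed by Milnor in 1957. For every ordinal $\kappa<\omega^2$ we find two links whose quotients $\pi/\pi_\kappa$ are isomorphic, preserving meridians and longitudes, and that are distinguished by a longer quotient. The distinction survives homology localisation, so it obstructs concordance. The links can be chosen to have vanishing Milnor invariants up to any given finite length. We also give examples with two components, the first of which is detected by a twisted triple linking number.
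\end{abstract}

\maketitle

\section{Introduction}

Let $L\subset S^3$ be an ordered, oriented link with exterior $X_L$ and group $\pi(L)$. The lower central series of a group $G$ continues through the ordinals: $G_1=G$, $G_{\kappa+1}=[G_\kappa,G]$, and $G_\kappa=\bigcap_{\alpha<\kappa}G_\alpha$ when $\kappa$ is a limit. Milnor's invariants record the position of the longitudes in $\pi(L)/\pi(L)_n$ for finite $n$. In the paper that introduced them, Milnor asked for a method of extracting information from the transfinite quotients~\cite[Problem~(b)]{Mil57}. Cha and Orr~\cite{ChaOrr} solved the corresponding problem for closed $3$--manifolds. This article treats links in $S^3$.

We say that $L$ and $L'$ \emph{agree to length $\kappa$} if there is an isomorphism
\[\pi(L)/\pi(L)_\kappa\xrightarrow{\ \cong\ }\pi(L')/\pi(L')_\kappa\]
that takes each pair (meridian, zero-framed longitude) to a conjugate of the corresponding pair. For finite $\kappa$ this is a refined form of equality of Milnor invariants. For instance, Davis, Nagel, Orson and Powell~\cite{DNOP} showed that two links agree to length $3$ exactly when their linking numbers and their refined triple linking numbers coincide.

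Links that are PL isotopic agree to every length. To obtain concordance invariants at transfinite lengths one first replaces $\pi(L)$ by its homology localisation $\wh\pi(L)$, which we recall in Section~\ref{sec:lcs}. We then speak of agreement \emph{after localisation}. This is implied by agreement, and also by concordance. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $d\geq 2$ there is a link $L\subset S^3$, with vanishing Milnor invariants of length less than $d$, that has the following property. For every ordinal $\kappa<\omega^2$ there are a link $L'\subset S^3$ and an ordinal $\kappa'<\omega^2$ such that:
\begin{enumerate}[(a)]
\item the links $L$ and $L'$ agree to length $\kappa$;
\item they do not agree to length $\kappa'$, even after localisation.
\end{enumerate}
In particular $L$ and $L'$ are neither concordant nor PL isotopic.
\end{theorem}

The last component of $L$ is a split unknot. The longitude of the last component of $L'$ is trivial modulo $\pi(L')_\kappa$ and nontrivial modulo $\wh\pi(L')_{\kappa'}$. So for $\kappa\geq\omega$ this component is linked with the others in a way that only the transfinite part of the series can see.

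The \emph{length} of the lower central series of $G$ is the least $\kappa$ with $G_\kappa=G_{\kappa+1}$. The same construction gives the next statement.

\begin{theorem}\label{thm:length}
For the link $L$ of Theorem~\ref{thm:main}, the lower central series of $\pi(L)$ and of $\wh\pi(L)$ both have length at least $\omega^2$.
\end{theorem}

\subsection{Two components and a triple linking number of length $\omega$}

The series of a knot group stops at its second term. Two components already suffice for new invariants in each range $\omega k<\kappa\leq\omega(k+1)$.

\begin{theorem}\label{thm:two}
For every $k\geq1$ there are $2$--component links $L,L'\subset S^3$, with groups $\pi$ and $\pi'$, such that:
\begin{enumerate}[(a)]
\item the links agree to length $\omega k$;
\item no isomorphism $\pi/\pi_{\omega(k+1)}\cong\pi'/\pi'_{\omega(k+1)}$ preserves the homology classes of the meridians, and the links are not concordant;
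\item for $k=1$, the exteriors are bordant rel.\ boundary over $B(\pi/\pi_n)$ for every finite $n$, but not over $B(\wh\pi/\wh\pi_\omega)$, whichever isomorphism $\wh\pi'/\wh\pi'_\omega\cong\wh\pi/\wh\pi_\omega$ is used.
\end{enumerate}
\end{theorem}

In~\cite{DNOP}, bordism rel.\ boundary over the abelianisation is detected by counting triple points of surfaces, that is by a triple cup product. The obstruction in (c) is a triple cup product as well. Its three factors have twisted coefficients, which become trivial modulo $2$, $3$ and $5$ respectively. The bordism class in (c) is the version for links of the length $\omega$ invariant $\theta_\omega$ of~\cite{ChaOrr}.

\subsection{Earlier work}

Levine~\cite{Lev89} introduced the algebraic closure of a group in order to study link concordance, and later found finitely presented groups whose series is longer than $\omega$~\cite{Lev91}. Cochran and Orr~\cite{CO98} found closed $3$--manifold groups of length at least $\omega2$, and Mikhailov~\cite{Mik16} found a one-relator group of length $\omega^2$. Cha and Orr~\cite{ChaOrr} defined invariants of closed $3$--manifolds at every ordinal and realised nontrivial values at $\omega$. For invariants of finite length with refined indeterminacy, see~\cite{HL98,DNOP,Stees}. To our knowledge, no links in $S^3$ were known to be distinguished by transfinite Milnor invariants, and no $3$--manifold group was known to have length at least $\omega^2$.

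Several of our tools are borrowed. Playing two primes against each other is a familiar way to produce elements of $G_\omega$; compare~\cite{CO98,Mik16}. The link between triangular representations and Massey products is due to Dwyer~\cite{Dwy75}. The characters that we use are of the kind known to give concordance invariants~\cite{Lev94,CNT20}. The operation in Section~\ref{sec:braid} is string link infection~\cite{CFT09}, and the commutator subgroups in Section~\ref{sec:cable} are studied in~\cite{LW11}.

\subsection{Links with vanishing Milnor invariants}

Each of our links has some nonzero Milnor invariant of finite length, and the method needs this. We do not decide whether a link all of whose finite length invariants vanish can have a nontrivial transfinite one. That case is tied to the residual nilpotence of the localisation of a free group, and to the Parafree Conjecture~\cite{CO98}.

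\subsection{Outline of the proof of Theorem~\ref{thm:main}}

We need elements of a link group that lie deep in the series but not in all of its terms. The group of a $(p,1)$--cable space contains a commutator that has $p$--power order in every nilpotent quotient. In Section~\ref{sec:cable} we show that commutators of such elements, for different primes, lie in transfinite terms of the series. In Section~\ref{sec:braid} we tie a braid into a link along deep elements, and show that the corresponding quotient of the group does not change. This gives (a).

For (b) we map to the groups of triangular matrices constructed in Section~\ref{sec:tri}. Each superdiagonal is a residually nilpotent module, so the series of such a group reaches the identity. However, the different matrix entries are residually nilpotent at different prime ideals, and this lets a deep commutator survive. Section~\ref{sec:main} combines these steps, and Section~\ref{sec:two} proves Theorem~\ref{thm:two}.

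\begin{convention}
Concordances are locally flat. We put $[a,b]=a^{-1}b^{-1}ab$, and iterated commutators are left-normed. The ordinal $\omega k$ is the sum of $k$ copies of $\omega$, and $G_0=G$. Matrix units are written $E_{ij}$.
\end{convention}

\section{Lower central series and localisation}\label{sec:lcs}

Homomorphisms respect the lower central series. If $N\subset G_\kappa$ is normal, then $(G/N)_\kappa=G_\kappa/N$ by transfinite induction. The three subgroups lemma gives $[G_\alpha,G_n]\subset G_{\alpha+n}$ for finite $n$, and hence
\begin{equation}\label{eq:omega}
[G_\alpha,G_\omega]\subset G_{\alpha+\omega}.
\end{equation}

\begin{definition}
Consider finite systems of equations $x_i=w_i(x_1,\dots,x_n)$, for $1\leq i\leq n$, where the $w_i$ are words with coefficients in $G$ in which every $x_j$ has exponent sum zero. The group $G$ is \emph{local} if every such system has exactly one solution in $G$.
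\end{definition}

We use the following version of Levine's algebraic closure.

\begin{theorem}[\cite{Lev89,Cha08}]\label{thm:closure}
Every group $G$ has a homomorphism to a local group $\wh G$ through which every homomorphism from $G$ to a local group factors uniquely. A homomorphism of finitely presented groups that is bijective on $H_1(-;\Z)$ and onto on $H_2(-;\Z)$ induces an isomorphism of these localisations.
\end{theorem}

\begin{lemma}\label{lem:inv}
\begin{enumerate}[(i)]
\item PL isotopic links agree to every length.
\item A concordance induces an isomorphism $\wh\pi(L)\cong\wh\pi(L')$ that preserves the pairs (meridian, longitude) up to conjugacy.
\item Links that agree to length $\kappa$ also do so after localisation.
\end{enumerate}
\end{lemma}

\begin{proof}
PL isotopy is generated by ambient isotopy and the removal of local knots. Removing a local knot kills the commutator subgroup of its group. That subgroup lies in every term of the series, which proves (i). For (ii), the exterior of a concordance is a compact homology cobordism rel.\ boundary, so Theorem~\ref{thm:closure} applies to both ends.

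For (iii), two solutions of a system that agree modulo $G_\alpha$ also agree modulo $G_{\alpha+1}$, because the exponent sums vanish. So solutions are unique in any group with trivial $\kappa$th term. They exist in any quotient of a local group. Therefore $\wh G/\wh G_\kappa$ is local, and it is universal among local groups with trivial $\kappa$th term that receive a map from $G$. Every such map factors through $G/G_\kappa$, so $G/G_\kappa$ determines $\wh G/\wh G_\kappa$.
\end{proof}

\section{Triangular groups}\label{sec:tri}

Let $H$ be a finitely generated free abelian group, and let $S\subset\Z H$ be the set of elements of augmentation $1$. Let $R=\mathcal O[y_1^{\pm1},\dots,y_N^{\pm1}]$, where $\mathcal O$ is generated over $\Z$ by a root of unity, and let $Q$ be its field of fractions. In this article a \emph{character} is a homomorphism $\chi\colon H\to R^\times$ of the form $\chi(g)=\theta(g)y^{\alpha(g)}$, where $\theta$ has finite order and $\alpha\colon H\to\Z^N$ is a homomorphism. Put $Z_\chi=\ker\alpha$, and let $I_\chi\subset R$ be the ideal generated by the elements $\chi(g)-1$.

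\begin{lemma}\label{lem:char}
Suppose that $\chi(Z_\chi)$ is a $p$--group for some prime $p$. Then $\chi$ becomes trivial under some ring homomorphism from $R$ to a field. In particular $I_\chi\neq R$ and $0\notin\chi(S)$.
\end{lemma}

\begin{proof}
Choose a homomorphism $\mathcal O\to\overline{\mathbb F}_p$. The image of $\theta^{-1}$ is trivial on $Z_\chi$, so it defines a homomorphism $\alpha(H)\to\overline{\mathbb F}_p^{\,\times}$. The target is divisible, so this extends over $\Z^N$. Use the extension to specialise the variables.
\end{proof}

\begin{const}[Triangular group]\label{const:tri}
Take characters $\psi_1,\dots,\psi_{n-1}$, and put $\chi_{ij}=\psi_i\cdots\psi_{j-1}$ for $1\leq i<j\leq n$. Take localisations $R_{ij}\subset Q$ of $R$ such that $R_{ij},R_{jl}\subset R_{il}$. Let $\U_1$ be the group of upper unitriangular $n\times n$ matrices with $(i,j)$ entry in $R_{ij}$. Let $\U_s$ be the subgroup in which the first $s-1$ superdiagonals vanish. The group $H$ acts by conjugation with
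\[D(g)=\operatorname{diag}(\chi_{1n}(g),\dots,\chi_{n-1,n}(g),1),\]
and we define $\B=\U_1\rtimes H$. We picture its elements as triangular matrices with diagonal $D(g)$.

The action of $\B$ on $\U_s/\U_{s+1}=\bigoplus_iR_{i,i+s}$ factors through $H$, and is given by $\chi_{i,i+s}$ on the $i$th summand.
\end{const}

\begin{proposition}\label{prop:tri}
\begin{enumerate}[(i)]
\item If $\chi_{ij}(S)\subset R_{ij}^\times$ for all $i<j$, then $\B$ is local.
\item If $I_{\chi_{ij}}R_{ij}\neq R_{ij}$ for all $i<j$, then $\B_{\omega(n-1)}=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The abelian group $\B/\U_1$ is local. Suppose that $\B/\U_s$ is local, and take a system of equations over $\B/\U_{s+1}$. Choose lifts $\tilde x_i$ of its solution modulo $\U_s$. Any solution has the form $x_i=a_i\tilde x_i$ with $a_i\in\U_s/\U_{s+1}$. The system becomes a linear equation $(1-J)a=b$, where the entries of $J$ lie in $\Z H$. Their augmentations are the exponent sums, which are zero. So $\det(1-J)\in S$, and there is exactly one solution.

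(ii) We have $\B_2\subset\U_1$. If $\B_\alpha\subset\U_s$, then the image of $\B_{\alpha+q}$ in each summand $R_{ij}$ of $\U_s/\U_{s+1}$ lies in $I_{\chi_{ij}}^qR_{ij}$. Krull's intersection theorem for the Noetherian domain $R_{ij}$ gives $\B_{\alpha+\omega}\subset\U_{s+1}$. Hence $\B_{\omega(n-1)}\subset\U_n=1$.
\end{proof}

\section{Commutators in cable spaces}\label{sec:cable}

Let $p$ be a prime. Consider a tubular neighbourhood of a knot, with meridian $\mu$, longitude $\lambda$ and core $c$. The \emph{cable space} $C$ is the exterior, in this solid torus, of the cable of slope $\mu\lambda^p$. It is the union of a collar of the boundary and a smaller solid torus along an annulus. Thus $C$ is aspherical, and
\begin{equation}\label{eq:cable}
\pi_1(C)=\langle\lambda,c\mid[\lambda,c^p]\rangle,\qquad c^p=\mu\lambda^p.
\end{equation}
We call $u=[\lambda,c]$ the \emph{cable commutator}.

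\begin{definition}
A normal subgroup $K\subset G$ is \emph{$p$--small} if $K/[K,G]$ has exponent dividing $p$.
\end{definition}

The relator in \eqref{eq:cable} is a product of $p$ conjugates of $u$. So the normal closure of $u$ is $p$--small in any group that receives a map from $\pi_1(C)$.

\begin{lemma}\label{lem:small}
Let $K\subset G$ be $p$--small. Let $N$ be a normal subgroup such that $[N,G,\dots,G]=1$, with $n$ copies of $G$. Then $[N,K]$ is a $p$--group. If $K\subset N$, then $K$ is a $p$--group.
\end{lemma}

\begin{proof}
Modulo $[K,G,G]$ we have $[x,g]^p=[x^p,g]=1$ for $x\in K$ and $g\in G$. So $[K,G]$ is $p$--small. Iterating this proves the last statement.

We prove the first by induction on $n$. By induction $[N,G,K]$ is a $p$--group, so we may factor it out. Put $M=[N,K]$. Modulo $[M,G]$, the three subgroups lemma shows that $N$ commutes with $[K,G]$. In that quotient $[x,y]^p=[x,y^p]=1$ for $x\in N$ and $y\in K$. So $M$ is $p$--small, and it is a $p$--group by the last statement.
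\end{proof}

Given normal subgroups $K_1,\dots,K_r$, define $K_T$ for nonempty $T\subset\{1,\dots,r\}$ by $K_{\{i\}}=K_i$ and
\[K_T=\prod_{T=T'\sqcup T''}[K_{T'},K_{T''}],\]
where $T'$ and $T''$ are nonempty.

\begin{proposition}\label{prop:deep}
Suppose that each $K_i$ is $p_i$--small in $G$, and that the primes $p_i$ are distinct. Then $K_T\subset G_{\omega(|T|-1)}$.
\end{proposition}

\begin{proof}
We use induction on $|T|$, the case $|T|=1$ being trivial. Fix $i\in T$. We first claim that
\begin{equation}\label{eq:rebracket}
K_T\subset\prod_{j\in T\sm\{i\}}[K_{T\sm\{j\}},K_j].
\end{equation}
Consider a factor $[K_{T'},K_{T''}]$ with $i\in T'$. For $T''=A\sqcup B$, the three subgroups lemma gives
\[[K_{T'},[K_A,K_B]]\subset[K_{T'\cup A},K_B]\,[K_{T'\cup B},K_A].\]
So \eqref{eq:rebracket} follows by induction on $|T''|$.

Put $N=G_{\omega(|T|-2)}$, and work modulo $[N,G,\dots,G]$ with $n$ copies of $G$. Each $K_{T\sm\{j\}}$ lies in $N$. By Lemma~\ref{lem:small}, the $j$th factor in \eqref{eq:rebracket} is then a normal $p_j$--subgroup. So every element of $K_T$ has finite order, and this order involves only primes $p_j$ with $j\in T\sm\{i\}$. As $i$ was arbitrary, $K_T$ is trivial in the quotient. Now intersect over all $n$.
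\end{proof}

The next lemma is well known; see~\cite{LW11}.

\begin{lemma}\label{lem:brunnian}
Let $F$ be free on $x_1,\dots,x_r$, and let $K_i$ be the normal closure of $x_i$. Then $\bigcap_{i\in T}K_i\subset K_T$.
\end{lemma}

\begin{proof}
Let $e_j$ be the endomorphism that kills $x_j$ and fixes the other generators. It preserves each $K_T$. For $j\notin T$ and $g\in K_T$, we claim that $e_j(g)\equiv g$ modulo $K_{T\cup\{j\}}$. This holds for a conjugate of $x_i$, since $e_j$ changes the conjugator by an element of $K_j$. It holds inductively for $[a,b]$ with $a\in K_{T'}$ and $b\in K_{T''}$. Indeed, modulo $K_{T\cup\{j\}}$, the group $K_{T'\cup\{j\}}$ centralises $K_{T''}$ and the group $K_{T''\cup\{j\}}$ centralises $K_{T'}$. The claim gives $K_T\cap K_j\subset K_{T\cup\{j\}}$, and the lemma follows.
\end{proof}

\section{Braiding}\label{sec:braid}

A pure braid $\beta$ on $r$ strands has zero-framed longitudes $\ell_1,\dots,\ell_r$ in the free group $F$ on its meridians $x_1,\dots,x_r$. Let $\beta_r$ be the pure braid whose first $r-1$ strands are straight, and whose last strand traces the loop $[x_1,\dots,x_{r-1}]$ in their complement. It becomes trivial when any strand is deleted. By Lemma~\ref{lem:brunnian}, its longitudes satisfy
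\begin{equation}\label{eq:long}
\ell_i\in K_{\{1,\dots,r\}\sm\{i\}}\subset F_{r-1}.
\end{equation}
Killing $x_r$ turns $\ell_r$ into a conjugate of $[x_1,\dots,x_{r-1}]$.

\begin{const}[Braiding]\label{const:braid}
Let $L$ be a link with group $\pi$, and let $\gamma_1,\dots,\gamma_r\in\pi$, where $r\geq3$. Represent these elements by an embedded wedge of circles. After crossing changes of the wedge with itself, we may assume that it is planar in $S^3$. Thickening a spanning disc gives a ball $D^2\times I$ with the following properties. It meets $L$ in vertical arcs. It contains $W=\Sigma\times I\subset X_L$, where $\Sigma$ is a disc with $r$ holes. The loop in $\Sigma\times\{0\}$ around the $i$th hole represents $\gamma_i$.

Replace the arcs in the $i$th hole by zero-framed parallels of the $i$th strand of $\beta_r$. Call the resulting link $L'$, and its group $\pi'$.
\end{const}

Put $Y=X_L\sm\operatorname{Int}W$ and $P=\pi_1(Y)$. Then $X_{L'}=Y\cup W'$, where $W'$ is the exterior of $\beta_r$. Let $\delta_i\subset\partial W$ be the based longitude of the $i$th strand of the trivial braid. It bounds a disc in $W$, and the curves $\gamma_i,\delta_i$ form a symplectic basis of $H_1(\partial W)$ up to sign. Van Kampen's theorem gives
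\begin{equation}\label{eq:vk}
\pi=P/\langle\!\langle\delta_i\rangle\!\rangle,\qquad
\pi'=P/\langle\!\langle\delta_i^{-1}\ell_i(\gamma_1,\dots,\gamma_r)\rangle\!\rangle.
\end{equation}
The $\ell_i$ are null-homologous. So the same curves in $Y$ are the meridians and zero-framed longitudes of both links.

\begin{proposition}\label{prop:agree}
Let $\kappa\geq2$. If $\ell_i(\gamma_1,\dots,\gamma_r)\in\pi_\kappa$ for all $i$, then $L$ and $L'$ agree to length $\kappa$, by an isomorphism compatible with the maps from $P$.
\end{proposition}

\begin{proof}
Let $\Delta\subset P$ be the normal closure of the $\delta_i$. The linking numbers with the $r$ cores of $W$ give a homomorphism $P\to\Z^r$ that takes the $\delta_i$ to a basis. These elements generate the central subgroup $\Delta/[\Delta,P]$, so
\[P/[\Delta,P]\cong\pi\times\Z^r.\]
The word $\ell_i(\gamma)$ has trivial second coordinate, so it lies in the $\kappa$th term of the series of this group.

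We show by induction that the image of $\Delta$ lies in $\pi'_\alpha$ for all $\alpha\leq\kappa$. Only the successor step needs an argument. Suppose that the image lies in $\pi'_\alpha$, with $\alpha<\kappa$. It is then central in $\pi'/\pi'_{\alpha+1}$, so the map $P\to\pi'/\pi'_{\alpha+1}$ factors through $\pi\times\Z^r$. This map therefore kills $\ell_i(\gamma)$, which equals $\delta_i$ in $\pi'$. This completes the induction.

Let $\overline P$ be the quotient of $P$ by both sets of relators in \eqref{eq:vk}. The kernels of $\pi\to\overline P$ and $\pi'\to\overline P$ lie in the $\kappa$th terms. Hence $\pi/\pi_\kappa\cong\overline P/\overline P_\kappa\cong\pi'/\pi'_\kappa$.
\end{proof}

\section{Longitudes of transfinite depth}\label{sec:main}

Fix $d\geq2$. Let $B$ be the closure of $\beta_d$, and let $J$ be its last component. Let $B_p$ be obtained by replacing $J$ with its cable of slope $\mu\lambda^p$. Write $A^p=\pi(B_p)$, and let $c_p,u_p\in A^p$ be the core and the cable commutator.

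\begin{lemma}\label{lem:block}
The Milnor invariants of $B_p$ of length less than $d$ vanish. There is a representation $\sigma_p$ of $A^p$ by upper triangular $d\times d$ matrices over $\Z[\zeta_p]$, where $\zeta_p$ is a primitive $p$th root of unity, with the following properties. The diagonal entries are $p$th roots of unity. The matrix $\sigma_p(c_p)$ is $\operatorname{diag}(\zeta_p,1,\dots,1)$. The matrix $\sigma_p(u_p)-1$ is a nonzero multiple of $E_{1d}$.
\end{lemma}

\begin{proof}
By \eqref{eq:long}, the longitudes of $B$ lie in the $(d-1)$st term of the series. The longitude of the cable is homologous to $\lambda^p$ in $C$, and $\pi_1(C)/\langle\!\langle\lambda\rangle\!\rangle$ is cyclic. So this longitude lies in the normal closure of $\lambda$. This proves the first statement.

The link $B\sm J$ is trivial. Let $\sigma_0$ be the representation of its group given by $x_j\mapsto1+E_{j,j+1}$. It sends $\lambda$ to the central element $1+E_{1d}$ of the unitriangular group. On $\pi(B)$ define
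\[\sigma_p(g)=\sigma_0(g)\,(1+E_{1d})^{-p\lk(g,J)}.\]
This sends $\lambda$ to $1+E_{1d}$ and $\mu\lambda^p$ to $1$. By \eqref{eq:cable} it extends over the cable space with the stated value on $c_p$. The value on $u_p=[\lambda,c_p]$ is then $1+(\zeta_p^{-1}-1)E_{1d}$.
\end{proof}

Let $L_0$ be the split union of $B_2$, $B_3$ and an unknot with meridian $m$. Its group is $G=A^2*A^3*\langle m\rangle$.

\begin{proposition}\label{prop:detect}
For every $k\geq1$ there are elements $w,w'\in G_{\omega k}$, a local group $\B$ with $\B_{\omega(4kd)}=1$, and a homomorphism $\rho\colon G\to\B$ with $\rho([w,w'])\neq1$.
\end{proposition}

\begin{proof}
\emph{The characters.} Put $H=H_1(A^2)\oplus H_1(A^3)$ and $n=4kd+1$. Divide the first $4kd$ indices into $4k$ consecutive blocks of size $d$, which are alternately of type $2$ and type $3$. Call $i\in\{1,\dots,n-1\}$ a \emph{connector} if $d$ divides $i$. Otherwise $i$ and $i+1$ lie in one block, and we give $i$ the type of that block.

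If $i$ is a connector, let $\psi_i$ send a basis of $H$ to new variables. If $i$ has type $p$, let $\psi_i$ on $H_1(A^p)$ be the ratio of the corresponding two diagonal entries of $\sigma_p$, and let it send a basis of the other summand to new variables. Let $R$ be the ring of Laurent polynomials in all these variables over $\Z[\zeta_6]$.

Every product $\chi$ of distinct characters $\psi_i$ satisfies the hypothesis of Lemma~\ref{lem:char}, and so does $\chi^{-1}$. Indeed, if all factors have type $p$, then $Z_\chi=H_1(A^p)$, where $\chi$ has order dividing $p$. For any other nonempty product, $Z_\chi=0$.

\emph{The group.} Let $R_{ij}$ be obtained from $R$ by inverting $\chi_{i'j'}(S)$ for all $i\leq i'<j'\leq j$. The group $\B$ of Construction~\ref{const:tri} is local by Proposition~\ref{prop:tri}(i). To apply part (ii), we need a homomorphism from $R_{ij}$ to a field under which $\chi_{ij}$ becomes trivial.

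Suppose first that $i,\dots,j-1$ all have type $p$. Send all variables to $1$, and map $\Z[\zeta_6]$ to $\overline{\mathbb F}_p$. Every $\chi_{i'j'}$ becomes trivial, so this map extends to $R_{ij}$.

Otherwise one of $i,\dots,j-1$ is a connector $e$. Substitute units of $R$ for the variables of $\psi_e$ so that $\chi_{ij}$ becomes trivial, and keep all other variables. If $\psi_e$ is not a factor of $\chi_{i'j'}$, then $\chi_{i'j'}$ is unchanged. If it is, then $\chi_{i'j'}$ becomes the inverse of the product of the remaining factors of $\chi_{ij}$. In both cases Lemma~\ref{lem:char} shows that no element of $\chi_{i'j'}(S)$ is sent to zero. So the substitution extends to $R_{ij}\to Q$. We conclude that $\B_{\omega(4kd)}=1$.

\emph{The representation.} For $g\in A^p$, let $\rho(g)$ be block diagonal with diagonal $D(g)$. On each block of type $p$ it is a scalar multiple of $\sigma_p(g)$, and elsewhere it is diagonal. Put $\rho(m)=1+\sum E_{i,i+1}$, summed over the connectors. This defines $\rho\colon G\to\B$.

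List the first and last indices of the blocks, followed by $n$, as $i_0<i_1<\dots<i_{8k}$. Put $e_j=E_{i_{j-1}i_j}$. The matrices $\rho(u_2)-1$, $\rho(u_3)-1$ and $\rho(m)-1$ are linear combinations, with nonzero coefficients, of the $e_j$ with $j\equiv1\bmod4$, with $j\equiv3\bmod4$, and with $j$ even, respectively.

The matrix $\rho(c_2c_3)$ is diagonal. Conjugation by it multiplies the $e_j$ by pairwise distinct scalars, since these are nonconstant monomials in disjoint sets of variables. Let $g_j$ range over the conjugates by powers of $c_2c_3$ of $u_2$, $u_3$ or $m$, according to the three cases for $j$. The Vandermonde determinant shows that $e_j$ lies in the $Q$--span of the resulting matrices $\rho(g_j)-1$.

\emph{The commutator.} Put
\[v_l=[g_{4l-3},g_{4l-2},g_{4l-1},g_{4l}],\qquad w=[v_1,\dots,v_k],\qquad w'=[v_{k+1},\dots,v_{2k}].\]
Each $v_l$ lies in the commutator of the normal closures of $u_2$ and $u_3$. So $v_l\in G_\omega$ by Proposition~\ref{prop:deep}, and $w,w'\in G_{\omega k}$ by \eqref{eq:omega}.

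All the $\rho(g_j)$ lie in the unitriangular group on the $8k+1$ indices $i_j$, and $[w,w']$ is a commutator of weight $8k$. So $\rho([w,w'])-1$ is the corresponding Lie bracket of the matrices $\rho(g_j)-1$. This bracket is $Q$--multilinear, and its value on $(e_1,\dots,e_{8k})$ is $E_{1n}$. It is therefore nonzero for some choice of the $g_j$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:length}]
Let $L$ be the split union of $L_0$ and an unknot $O$. Its Milnor invariants of length less than $d$ vanish by Lemma~\ref{lem:block}. Given $\kappa$, choose $k$ with $\kappa\leq\omega k$, and take $w$, $w'$ and $\rho$ from Proposition~\ref{prop:detect}.

Choose a ball as in Construction~\ref{const:braid} for $L_0$, with $\gamma_1=w$, $\gamma_2=w'$ and an empty third hole. Place $O$ parallel to $\delta_3$, running once through that hole. Let $L'$ be the result of braiding $L$ by $\beta_3$. By \eqref{eq:long}, each $\ell_i(\gamma)$ lies in the normal closure of $w$ and $w'$, and hence in $\pi(L)_{\omega k}$. Proposition~\ref{prop:agree} gives (a).

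The first two strands of $\beta_3$ are straight. So $L'$ is the union of $L_0$ and a knot that represents the conjugacy class of $[w,w']$ in $G$. The composite $\pi(L')\to G\to\B$ is thus nontrivial on the last longitude. Put $\kappa'=\omega(4kd)$. Since $\B$ is local and $\B_{\kappa'}=1$, the composite factors through $\wh\pi(L')/\wh\pi(L')_{\kappa'}$. The last longitude of $L'$ is therefore nontrivial in this group, while that of $L$ is trivial. This proves (b), and Lemma~\ref{lem:inv} gives the final sentence of Theorem~\ref{thm:main}.

The element $w$ lies in the $\omega k$th term for both $\pi(L)$ and $\wh\pi(L)$. It does not lie in the $\kappa'$th term, since $\rho(w)\neq1$. So both series have length greater than $\omega k$, for every $k$.
\end{proof}

\section{Links with two components}\label{sec:two}

Fix $k\geq1$, put $r=k+2$, and let $p_1,\dots,p_r$ be the first $r$ primes. Start with a positive Hopf link $J\cup J_0$, and let $J_i$ be the cable of $J_{i-1}$ of slope $\mu\lambda^{p_i}$. Put $L=J\cup J_r$. Its exterior $X$ is a chain of cable spaces $C_1,\dots,C_r$. Let $c_i,u_i\in\pi$ be the core and the cable commutator of $C_i$.

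Let $L'$, with exterior $X'$, be obtained from $L$ by Construction~\ref{const:braid} with $\gamma_i=u_i$. By \eqref{eq:long} and Proposition~\ref{prop:deep}, each $\ell_i(\gamma)$ lies in $\pi_{\omega k}$. So Proposition~\ref{prop:agree} proves Theorem~\ref{thm:two}(a).

\subsection{Twisted cohomology}

Let $H=H_1(X)=H_1(X')$, with basis the meridians $m_1,m_2$. Computing linking numbers gives
\[[c_i]=(p_1\cdots p_{i-1})\,m_1+(p_{i+1}\cdots p_r)\,m_2.\]
These classes are primitive and pairwise linearly independent. The homology of each boundary torus of each $C_i$ maps onto a subgroup of finite index in $H$.

Call a character $\chi$ \emph{generic} if $Z_\chi=0$. Say that it has \emph{type $i$} if $Z_\chi=\langle c_i\rangle$ and $\chi(c_i)$ is a primitive $p_i$th root of unity. Lemma~\ref{lem:char} applies to both kinds. We write $H^*(-;\chi)$ for cohomology with coefficients in $Q$, twisted by $\chi$.

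\begin{lemma}\label{lem:coh}
Let $\chi$ be generic or of some type. Then all the boundary tori of the $C_j$ are $\chi$--acyclic, and $C_j$ is $\chi$--acyclic unless $\chi$ has type $j$. If $\chi$ has type $i$, then $H^*(X;\chi)\cong H^*(C_i;\chi)$, and evaluation on $u_i$ is an isomorphism $H^1(X;\chi)\to Q$.
\end{lemma}

\begin{proof}
An aspherical space is $\chi$--acyclic if $\chi$ is nontrivial on the centre of its fundamental group. This applies to the tori. It applies to $C_j$ unless $\chi$ has type $j$, since $c_j^{p_j}$ is central. The Mayer--Vietoris sequence gives $H^*(X;\chi)=\bigoplus_jH^*(C_j;\chi)$.

A cocycle on $C_i$ is an action on $Q$ by affine maps with linear part $\chi$. If $\chi$ has type $i$, then $c_i^{p_i}$ automatically acts trivially. So by \eqref{eq:cable} the values on the two generators are arbitrary. The cocycle is a coboundary exactly when the two maps have a common fixed point. As $\chi(c_i)\neq1$, this happens exactly when they commute.
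\end{proof}

\begin{lemma}\label{lem:psi}
There are characters $\psi_i$ of type $i$, for $1\leq i\leq r-1$, such that $\chi_{1r}$ has type $r$ and $\chi_{ij}$ is generic for $2\leq j-i\leq r-2$.
\end{lemma}

\begin{proof}
Choose surjections $n_i\colon H\to\Z$ with kernel $\langle c_i\rangle$, and characters $\theta_i$ of order $p_i$ with $\theta_i(c_i)\neq1$. The integers $e_i=n_i(c_r)$ are nonzero for $i<r$. Put $\psi_i(g)=\theta_i(g)q_i^{n_i(g)}$, where
\[q_i=y_i^{e_{r-1}}\quad(i\leq r-2),\qquad q_{r-1}=\xi\prod_{i\leq r-2}y_i^{-e_i}.\]
Then $\chi_{1r}(c_r)=\xi^{e_{r-1}}\prod_i\theta_i(c_r)$. Choose the root of unity $\xi$ so that this has order $p_r$.

Modulo roots of unity, every multiplicative relation among the $q_i$ has exponent vector proportional to $(e_i)$. In particular any $r-2$ of them are independent. The $n_i$ are pairwise independent, so the subgroups $Z_{\chi_{ij}}$ are as claimed.
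\end{proof}

\subsection{Regular representations}

Form $\B$ from these characters, with $n=r$ and all $R_{ij}=Q$. It is local by Proposition~\ref{prop:tri}(i). All homomorphisms to $\B$ and its quotients below are required to lift the given map to $H$. A homomorphism to $\B$ determines cocycles $a_1,\dots,a_{r-1}$ on the first superdiagonal. Call it \emph{regular} if none of these is a coboundary.

We use two standard facts about a homomorphism to $\B/\U_s$. The obstruction to lifting it to $\B/\U_{s+1}$ lies in $H^2(-;\U_s/\U_{s+1})$. Two lifts differ by a cocycle, and they are conjugate if it is a coboundary.

\begin{proposition}\label{prop:exists}
For $s\leq r-1$, every homomorphism $\pi\to\B/\U_s$ kills $u_r$. Every homomorphism $\pi\to\B/\U_{r-1}$ lifts to $\B$. The group $\pi$ has a regular representation.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:coh} and~\ref{lem:psi}, the space $C_r$ is $\chi_{ij}$--acyclic whenever $j-i\leq r-2$. So, working up one superdiagonal at a time, the restriction to $\pi_1(C_r)$ of a map to $\B/\U_s$ is conjugate to the diagonal one. This restriction is abelian, so it kills $u_r$, and it lifts to $\B$. Since $H^2(X;\chi_{1r})\cong H^2(C_r;\chi_{1r})$, the obstruction to the last lift vanishes on $X$ too.

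Finally, choose nonzero classes in the groups $H^1(X;\psi_i)$. They define a map to $\B/\U_2$. This lifts to $\B/\U_{r-1}$, because $X$ is acyclic for generic characters, and then to $\B$.
\end{proof}

\begin{proposition}\label{prop:none}
The group $\pi'$ has no regular representation.
\end{proposition}

\begin{proof}
Suppose that $\rho$ is one, and regard it as a representation of $P$. All $\rho(\gamma_i)$ and $\rho(\delta_i)$ lie in $\U_1$, and $\rho(\delta_i)=\rho(\ell_i(\gamma))$.

Assume that all $\rho(\delta_i)$ lie in $\U_s$, where $s\leq r-1$. Then $\rho$ induces a map $\pi\to\B/\U_s$, so $\rho(\gamma_r)\in\U_s$ by Proposition~\ref{prop:exists}. By \eqref{eq:long}, it follows that $\rho(\delta_i)\in[\U_1,\U_s]\subset\U_{s+1}$ for $i<r$, and that $\rho(\delta_r)\in\U_{r-1}$. By induction we obtain $\rho(\delta_i)=1$ for $i<r$, together with a map $\phi\colon\pi\to\B/\U_{r-1}$.

The cocycles $a_i$ therefore descend to $\pi$, where they are not coboundaries. By Lemma~\ref{lem:coh}, the value $a_i(u_j)$ is nonzero for $i=j$ and zero otherwise. Substitute $\rho(\gamma_j)-1$ for $X_j$ in the Magnus expansion of $\ell_r\in F_{r-1}$. The only monomial of positive degree that contributes is $X_1\cdots X_{r-1}$, whose coefficient is $1$. Thus
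\[\rho(\delta_r)=1+a_1(u_1)\cdots a_{r-1}(u_{r-1})\,E_{1r}\neq1.\]

By Proposition~\ref{prop:exists}, the map $\phi$ lifts to $\pi\to\B$. On $P$, this lift and $\rho$ differ by a cocycle $z$ with coefficients in $\chi=\chi_{1r}$. We have $z(\delta_i)=0$ for $i<r$ and $z(\delta_r)\neq0$. Since $\chi^{-1}$ has type $r$, there is a class $b\in H^1(X;\chi^{-1})$ with $b(\gamma_r)\neq0$. It vanishes on all the $\delta_i$.

The class $z\cup b\in H^2(Y;Q)$ evaluates to zero on $\partial Y$. The two tori contribute nothing, as they are $\chi$--acyclic. On $\partial W$ the character $\chi$ is trivial, and the contribution is
\[\sum_i\pm z(\delta_i)\,b(\gamma_i)=\pm z(\delta_r)\,b(\gamma_r)\neq0.\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(b)]
Take a regular representation of $\pi$. Let $f\in R$ be a common denominator for its entries on a finite generating set. After conjugation by $\operatorname{diag}(f^{r-1},\dots,f,1)$, it takes values in the triangular group with all $R_{ij}=R$. By Lemma~\ref{lem:char} and Proposition~\ref{prop:tri}(ii), it factors through $\pi/\pi_{\omega(k+1)}$. An isomorphism as in (b) would then give a regular representation of $\pi'$, contrary to Proposition~\ref{prop:none}.

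A concordance would give an isomorphism $\wh\pi\cong\wh\pi'$ over $H$. Since $\B$ is local, our representation extends to $\wh\pi$, and we may restrict it to $\pi'$. Each $a_i$ defines a homomorphism to the local group $Q\rtimes H$. It is a coboundary exactly when this homomorphism is conjugate to the one with values in $H$. By uniqueness of extensions to the localisation, this condition is the same for $\pi$, for $\wh\pi$ and for $\pi'$. So we again obtain a regular representation of $\pi'$.
\end{proof}

\subsection{Bordism rel.\ boundary}

As in~\cite{DNOP}, form $-X\cup X'$ by identifying meridians and longitudes. Given maps of $X$ and $X'$ to $B\Gamma$, we call them \emph{bordant rel.\ boundary} if $-X\cup X'$ bounds a compact oriented $4$--manifold $V$ with a map to $B\Gamma$ that restricts to the given homotopy classes.

\begin{proof}[Proof of Theorem~\ref{thm:two}(c)]
Here $r=3$. The maps of $X$ and $X'$ to $B(\pi/\pi_n)$ can be chosen to agree on $Y$. Attaching $Y\times I$ shows that $-X\cup X'$ is bordant to $Z=-W\cup W'$. The group $\pi_1(Z)$ is generated by $\gamma_1,\gamma_2,\gamma_3$, and $H_1(Z)\cong\Z^3$. By Lemma~\ref{lem:small}, the orders of these generators in $\pi/\pi_n$ are powers of $2$, $3$ and $5$. As $\pi/\pi_n$ is nilpotent, they generate a cyclic group. So the map from $Z$ factors through a circle, and $\Omega_3(S^1)=0$.

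Now suppose that $V$ is a bordism over $\Gamma=\wh\pi/\wh\pi_\omega$. Put $\psi_3=(\psi_1\psi_2)^{-1}$, and choose nonzero classes $a_i\in H^1(X;\psi_i)$ for $i=1,2,3$. After clearing denominators, $a_i$ is a homomorphism to $\psi_i(S)^{-1}R\rtimes H$. By Lemma~\ref{lem:char} and Proposition~\ref{prop:tri}, this group is local and has trivial $\omega$th term. So $a_i$ comes from $\Gamma$, and it extends over $V$. Its restriction to $X'$ is nonzero, by the uniqueness argument in the previous proof.

The boundary tori are acyclic, so the \emph{twisted triple linking number}
\[\tau(X)=\langle a_1\cup a_2\cup a_3,[X,\partial X]\rangle\in Q\]
is defined, as is $\tau(X')$. The existence of $V$ gives $\tau(X)=\tau(X')$.

The product $a_1\cup a_2$ is, up to sign, the obstruction to lifting from $\B/\U_2$ to $\B$. It vanishes on $X$ by Proposition~\ref{prop:exists}, so $\tau(X)=0$. It is nonzero on $X'$ by Proposition~\ref{prop:none}. Cocycles with coefficients in $\psi_3$ factor through the $\omega$th quotient, so (a) and Lemma~\ref{lem:coh} show that $H^1(X';\psi_3)$ has dimension one. It is thus spanned by $a_3$. Poincar\'e duality gives $\tau(X')\neq0$, a contradiction.
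\end{proof}

\end{document}
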